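\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{property}[theorem]{Property}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\tr}{\operatorname{tr}}

\title{Optimal Short Cycle Removal without the Exact Triangle Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that triangle problems in sparse graphs remain as hard when the graph has no more $4$-cycles than a random graph.

Chan and Xu [SOSA 2024] proved that Exact Triangle with few zero-weight $4$-cycles is hard under the Exact Triangle hypothesis. It followed that this hypothesis implies the hardness of All-Edges Sparse Triangle with few $4$-cycles, and with it lower bounds for $4$-cycle listing and approximate distance oracles. Alman and Vassilevska Williams [2026] have since refuted the hypothesis. We obtain the same consequences from the weakest possible assumption: All-Edges Sparse Triangle in graphs of degree $\sqrt n$ is \emph{equivalent} to its special case in which every edge lies on at most $\sqrt n$ four-cycles. The reduction is deterministic, loses only a constant factor in the saving in the exponent, and does not need $\omega=2$. It works for every degree $n^\beta$, and also for Triangle Detection and Exact Triangle.

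As a further consequence, $4$-Cycle Detection requires $m^{5/4-o(1)}$ time unless Triangle Detection in graphs of degree $\sqrt n$ has a truly subquadratic algorithm. The previous bound, by Abboud, Bringmann, Khoury and Zamir [STOC 2022], is only $m^{7/6-o(1)}$ even if $\omega=2$.
\end{abstract}

\section{Introduction}

In this paper, we give a self-reduction that removes short cycles from an arbitrary instance of a triangle problem. It recovers a family of conditional lower bounds that recently lost their hypothesis, and it raises the lower bound for detecting a $4$-cycle.

We consider four \emph{triangle problems}. Triangle Detection asks whether a graph has a triangle. All-Nodes and All-Edges Sparse Triangle ask, for each node or each edge, whether it lies in a triangle. Exact Triangle asks whether a graph with polynomially bounded integer edge weights has a triangle of weight zero. In an $n$-node graph of maximum degree $d$, all four can be solved in $\OO(nd^2)$ time by trying every path of length two.\footnote{$\OO$ hides polylogarithmic factors, and $\omega<2.4$ is the matrix multiplication exponent~\cite{CW90}. We work in the Word-RAM model with $O(\log n)$-bit words. All hypotheses and lower bounds refer to randomized algorithms.} For $d\le\sqrt n$, no polynomial improvement is known, even if $\omega=2$.

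\begin{hypothesis}[All-Edges hypothesis]\label{hyp:ae}
All-Edges Sparse Triangle on $n$-node graphs of maximum degree at most $n^\beta$ requires $n^{1+2\beta-o(1)}$ time.
\end{hypothesis}

\begin{hypothesis}[Detection hypothesis]\label{hyp:det}
The same holds for Triangle Detection.
\end{hypothesis}

Unless we say otherwise, we mean the case $\beta=1/2$. Hypothesis~\ref{hyp:ae} is then the conclusion of the reduction from Exact Triangle in~\cite{VX20}, and Hypothesis~\ref{hyp:det} is the one used in~\cite{ABKZ22}.

\paragraph{Triangle problems with few $4$-cycles.}
Reductions from triangle problems to cycle and distance problems need instances with few short cycles. A graph of degree $\sqrt n$ can have about $n^{2.5}$ four-cycles, while a random one has about $n^2$. Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ22} gave the first self-reduction that closes part of this gap. It leaves an excess of $n^{(\omega-1)/4}\ge n^{1/4}$ over the random count.

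Later work removed the excess by starting from a stronger hypothesis. Jin and Xu~\cite{JX23} and Abboud, Bringmann and Fischer~\cite{ABF23} started from $3$SUM and used additive combinatorics. Chan and Xu~\cite{CX24} weakened the assumption to the Exact Triangle hypothesis, which says that Exact Triangle needs $n^{3-o(1)}$ time. Their main theorem is that this hypothesis implies hardness for instances with at most $n^3$ zero-weight closed $4$-walks. A reduction from~\cite{JX23} turns such instances into All-Edges Sparse Triangle instances with $O(n^2)$ four-cycles.

Alman and Vassilevska Williams~\cite{AV26} recently solved Exact Triangle in $O(n^{2.9983})$ time and $3$SUM in $O(n^{1.9992})$ time. The lower bounds of~\cite{JX23,ABF23,CX24} therefore rest on false hypotheses. The new algorithm is for lopsided triangle instances, and to our knowledge Hypotheses~\ref{hyp:ae} and~\ref{hyp:det} remain open. The best consequences known from them, however, were the weaker bounds of~\cite{ABKZ22}.

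We remove the excess by a self-reduction. Our target is the following property.

\begin{property}\label{prop}
The graph is tripartite, has $n$ nodes and maximum degree at most $d=n^\beta$, and every edge lies on at most $\max\{d,\,d^3/n\}$ four-cycles.
\end{property}

Such a graph has $O(nd^2+d^4)$ closed $4$-walks. This is optimal up to a constant factor, since every $d$-regular graph has at least $\max\{nd^2,d^4\}$ of them.

\begin{theorem}\label{thm:main}
Let $\Pi$ be one of the four triangle problems, and let $\eta\in(0,1]$ be such that $\Pi$ has an $O(n^{3-\eta})$-time deterministic algorithm on all graphs. Let $0<\eps\le\beta<1$. If $\Pi$ can be solved in $O(n^{1+2\beta-\eps})$ time on graphs with Property~\ref{prop}, then it can be solved in $O(n^{1+2\beta-\delta})$ time on all graphs of maximum degree at most $n^\beta$, where $\delta=\beta^2\eta\eps/300$. The reduction is deterministic.
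\end{theorem}

We can take $\eta=0.6$ for the three unweighted problems, by matrix multiplication, and $\eta=0.0017$ for Exact Triangle, by~\cite{AV26}. The converse implication is trivial, so no weaker hypothesis can give hardness under Property~\ref{prop}.

For Exact Triangle, Chan and Xu's condition is a bound of $nd^2$ on the zero-weight closed $4$-walks in the case $d=n$, which is now known to be easy. For $d\le\sqrt n$, Theorem~\ref{thm:main} gives the bound $O(nd^2)$ for the closed $4$-walks of all weights together.

\paragraph{Cycle listing, distance oracles and $4$-Cycle Detection.}
It follows that the lower bounds derived in~\cite{JX23,CX24} from All-Edges Sparse Triangle with few short cycles hold under Hypothesis~\ref{hyp:ae} alone. These include the bounds for $4$-cycle enumeration, offline approximate distance oracles, dynamic approximate shortest paths and all-nodes shortest cycles. Table~\ref{tab} lists three bounds that we prove in full.

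The first two exponents were known under $3$SUM~\cite{JX23,ABF23}, and the first is tight~\cite{JX23,AKLS23}. The third is new. The route through $3$SUM or Exact Triangle did not reach detection problems, and the recent bounds for Triangle Detection in $H$-free graphs~\cite{AASW26} concern denser patterns $H$.

\begin{table}[ht]
\centering
\begin{tabular}{lcccc}
\hline
Problem & Hypothesis & \cite{ABKZ22}, if $\omega=2$ & This paper & Upper bound\\
\hline
$4$-cycle listing (beyond output) & \ref{hyp:ae} & $5/4$ & $4/3$ & $4/3$\\
Stretch-$k$ oracle (preprocessing) & \ref{hyp:ae} & $\approx 1+\frac1{4k}$ & $1+\frac1k$ & $1+O(\frac1k)$ \cite{TZ05}\\
$4$-Cycle Detection & \ref{hyp:det} & $7/6$ & $5/4$ & $4/3$ \cite{AYZ97}\\
\hline
\end{tabular}
\caption{Exponents of the number $m$ of edges. The bounds of~\cite{ABKZ22} are smaller if $\omega>2$. Ours do not depend on $\omega$.}\label{tab}
\end{table}

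\paragraph{Technique.}
The outline is the one used in~\cite{ABKZ22} and~\cite{CX24}. While there are too many $4$-cycles, we find a dense piece, deal with its triangles and delete it. Afterwards we cut the graph into slices. As in~\cite{ABKZ22}, an edge $ab$ on many $4$-cycles gives a dense pair of sets, namely the neighborhoods of $a$ and $b$. In that work the pair is handled by matrix multiplication, which only pays off for very dense pairs.

We use two further ideas. First, if a pair is expensive to handle by brute force, then the paths responsible for the cost lead to a better pair. After a constant number of such moves, we reach either a cheap pair or a small set that keeps a large share of its edges inside. (This is in the spirit of the passage from many closed walks to a small non-expanding set in~\cite{ABS15}.) Second, this small set is a denser instance of the same problem, so we recurse on it. Only graphs that are almost complete are given to the $O(n^{3-\eta})$-time algorithm, which is why the value of $\omega$ hardly matters.

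\section{Removing a Dense Pair}\label{sec:pair}

In this section, $G$ is an $n$-node graph of maximum degree at most $d$, where $n\le d^{O(1)}$, and $M=d^\mu$ for a constant $\mu>0$. Adjacency lists are kept in search trees, so an edge can be looked up or deleted in $\OO(1)$ time.

For a set $X$ of nodes, $\deg_X(z)$ is the number of neighbors of $z$ in $X$. For a pair $P=(X,Y)$ of node sets, which may overlap, let $e(P)=e(X,Y)=\sum_{y\in Y}\deg_X(y)$. We only consider pairs with $e(P)>0$. The \emph{size}, \emph{degree} and \emph{density} of $P$ are
\[
e(P),\qquad g(P)=\frac{e(P)}{\max\{|X|,|Y|\}},\qquad p(P)=\frac{e(P)}{|X||Y|}.
\]
We write $P'\succeq P/K$ if each of these three quantities for $P'$ is at least $1/K$ times its value for $P$. Since $e(P)\le d\min\{|X|,|Y|\}$, we have
\begin{equation}\label{eq:side}
\max\{|X|,|Y|\}\le d/p(P).
\end{equation}

Let $\ell=(1+\lfloor\log_2d\rfloor)^2$. We call $P$ \emph{cheap} if $\sum_z\deg_X(z)\deg_Y(z)\le4\ell\, d\,e(P)/M$, where the sum is over all nodes. We call $P$ \emph{full} if $g(P)\ge d/M^4$.

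\begin{lemma}\label{lem:step}
In $\OO(d\max\{|X|,|Y|\})$ time, we can decide whether $P=(X,Y)$ is cheap and, if it is not, find a nonempty set $Z$ with
\begin{equation}\label{eq:step}
e(X,Z)\cdot e(Z,Y)\ \ge\ d\,|Z|\,e(X,Y)/M.
\end{equation}
Both $(X,Z)$ and $(Z,Y)$ are then $\succeq P/M$.
\end{lemma}
\begin{proof}
We compute the nonzero values of $\deg_X$ and $\deg_Y$ by scanning the adjacency lists of $X$ and $Y$. Split the nodes at which both are nonzero into at most $\ell$ classes, according to $i=\lfloor\log_2\deg_X(z)\rfloor$ and $j=\lfloor\log_2\deg_Y(z)\rfloor$. If $P$ is not cheap, some class $Z$ contributes more than $4d\,e(P)/M$ to the sum, so $|Z|2^{i+j}\ge d\,e(P)/M$. As $e(X,Z)\ge2^i|Z|$ and $e(Z,Y)\ge2^j|Z|$, we get~\eqref{eq:step}.

Substituting $e(Z,Y)\le d|Z|$ and $e(Z,Y)\le d|Y|$ into~\eqref{eq:step} gives, respectively,
\[
e(X,Z)\ge\frac{e(X,Y)}{M}\qquad\text{and}\qquad\frac{e(X,Z)}{|Z|}\ge\frac{e(X,Y)}{M|Y|}.
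\]
Together these imply $(X,Z)\succeq P/M$. The other pair is symmetric.
\end{proof}

The next lemma is the main step of the reduction.

\begin{lemma}\label{lem:walk}
Given a pair $P_0$ with $g(P_0)\ge M^9$, we can find a pair $P\succeq P_0/M^4$ that is cheap or full, in $\OO(d\,e(P)/M)$ time. Both sides of $P$ have at most $e(P)/M$ nodes.
\end{lemma}
\begin{proof}
We move from pair to pair, starting at $P_0$. If the current pair $(X,Y)$ is cheap, we stop. Otherwise, we take the set $Z$ from Lemma~\ref{lem:step} and proceed according to the stage that we are in.

\paragraph{First stage.}
Suppose that $e(Z,Y)<d\min\{|Z|,|Y|\}/M^2$. Then~\eqref{eq:step} gives $e(X,Z)>Me(X,Y)$ and $e(X,Z)/|Z|>Me(X,Y)/|Y|$. We move to $(X,Z)$, which multiplies the size, degree and density by at least $M$.

Otherwise, we move to $(Z,Y)$, losing a factor of at most $M$, and enter the second stage. We rename the sides of the new pair so that
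\begin{equation}\label{eq:inv}
|X|\le|Y|\qquad\text{and}\qquad e(X,Y)\ge d|X|/M^2.
\end{equation}

\paragraph{Second stage.}
We maintain~\eqref{eq:inv}. Let $\alpha=e(X,Z)/(d|X|)$ and $\alpha'=e(Z,Y)/(d|Z|)$. Both are at most $1$, and $\alpha\alpha'\ge M^{-3}$ by~\eqref{eq:step} and~\eqref{eq:inv}. So both are at least $M^{-3}$, and one of them is at least $M^{-2}$.
\begin{itemize}
\item If $|Z|\le M|X|$, then $e(X,Z)\ge d|X|/M^3\ge d\max\{|X|,|Z|\}/M^4$. We stop at the full pair $(X,Z)$.
\item Otherwise, if $|Z|\ge|Y|/M$, then $(Z,Y)$ is full for the same reason, and we stop there.
\item Otherwise, $M|X|<|Z|<|Y|/M$. We move to $(X,Z)$ if $\alpha\ge M^{-2}$, and to $(Z,Y)$ if not. This preserves~\eqref{eq:inv}. Either $|X|$ grows or $|Y|$ shrinks by a factor of more than $M$, and the other side is unchanged.
\end{itemize}

\paragraph{Analysis.}
Under~\eqref{eq:inv}, the size, degree and density lie between $M^{-2}$ and $1$ times $d|X|$, $d|X|/|Y|$ and $d/|Y|$, respectively. The moves of the third bullet never decrease these three expressions. Hence any number of such moves lose a factor of at most $M^2$ in total. Entering the second stage and making the last move each lose at most $M$. Thus $P''\succeq P'/M^4$ whenever $P''$ is visited after $P'$.

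There are $O(\log_Mn)=O(1)$ moves, because $e(X,Y)\le nd$ in the first stage and $1\le|Y|/|X|\le n$ in the second. If $P$ is the last pair, then the larger side of any visited pair $P'$ has
\[
\frac{e(P')}{g(P')}\le\frac{M^4e(P)}{g(P_0)/M^4}\le\frac{e(P)}M
\]
nodes. The time bound now follows from Lemma~\ref{lem:step}.
\end{proof}

\begin{lemma}\label{lem:remove}
Let $P=(X,Y)$ be the pair found in Lemma~\ref{lem:walk}. In $\OO(d\,e(P)/M)$ time, we can compute a list of triangles and a set $S'$ of nodes such that every triangle with an edge between $X$ and $Y$ is on the list or lies inside $S'$. Moreover,
\[
|S'|\le3M^9\min\{e(P)/d,\ d/p(P_0)\},
\]
and $S'$ is either empty or has at least $d/M^4$ nodes.
\end{lemma}
\begin{proof}
If $P$ is cheap, we enumerate all walks $x,z,y$ with $x\in X$ and $y\in Y$, test whether $xy$ is an edge, and let $S'=\emptyset$.

If $P$ is full, let $Z=\{z:\deg_X(z)>d/M^5\}$ and $S'=X\cup Y\cup Z$. We enumerate only the walks with $z\notin Z$. As $|Y|\le M^4e(P)/d$, their number is at most $(d/M^5)\cdot d|Y|\le d\,e(P)/M$.

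Since $|Z|\le M^5|X|$, we have $|S'|\le3M^5\max\{|X|,|Y|\}$. This maximum is at most $M^4e(P)/d$ because $P$ is full, and at most $M^4d/p(P_0)$ by~\eqref{eq:side}. Finally, $|S'|\ge\min\{|X|,|Y|\}\ge g(P)\ge d/M^4$.
\end{proof}

\section{Triangle Problems with Few \texorpdfstring{$4$}{4}-Cycles}\label{sec:main}

Suppose that the nodes of a tripartite graph with parts $V_1,V_2,V_3$ are colored. A \emph{slice} is the subgraph induced by choosing one color in each part. Every triangle lies in exactly one slice. To choose the colors deterministically, we use a standard application of conditional expectations~\cite{Rag88}.

\begin{lemma}\label{lem:color}
Let $\mathcal F$ be a family of nonempty subsets of an $n$-element set, and let $s,|\mathcal F|\le n^{O(1)}$. In $\OO(n+s\sum_{F\in\mathcal F}|F|)$ time, we can color the elements with $s$ colors so that each $F\in\mathcal F$ has at most $2|F|/s+O(\log n)$ elements of each color.
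\end{lemma}
\begin{proof}
Color the elements one at a time. Let $y_F$ be the number of colored elements of $F$, and $x_{F,c}$ the number with color $c$. The potential $\sum_{F,c}2^{x_{F,c}}(1+1/s)^{-y_F}$ starts at $s|\mathcal F|$, and giving the next element a uniformly random color preserves its expectation. We choose the color that minimizes it, which only involves the sets containing that element. Working with $O(\log n)$-bit floating-point numbers costs a constant factor in the final potential. At the end, $2^{x_{F,c}}\le O(s|\mathcal F|)\,e^{|F|/s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal A$ be the assumed algorithm. If it is randomized, we make its error polynomially small by repetition.

Given an input with $n_0$ nodes, take three copies of the node set and copy each edge, with its weight, between every two different copies. It suffices to solve $\Pi$ on the resulting tripartite graph $G$. It has $n=3n_0$ nodes and maximum degree at most $d:=3n_0^\beta$, and $n\le d^{1/\beta}$. We may assume that $d$ is large. Set
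\[
M=d^{\beta\eta\eps/280},\qquad R=\lceil M^{10}\rceil,\qquad T=3R.
\]
We solve $\Pi$ in $\OO(nd^2/M)$ time, which is $O(n_0^{1+2\beta-\delta})$.

Call a triangle \emph{covered} if we have listed it, or if it lies in a subgraph on which we have solved $\Pi$. Once all triangles are covered, the answer is obtained by combining the list with the answers for the subgraphs.

\paragraph{The algorithm.}
We keep one global copy of $G$, from which edges are deleted over time, and call the following procedure on the set of all nodes.

\medskip\noindent
$\Solve(S)$:
\begin{enumerate}
\item If $|S|\le d^{1+\eta/4}$, run the $O(|S|^{3-\eta})$-time algorithm on $G[S]$ and return.

\item Let $N=(|S|/d)^{1/(1-\beta)}$ and $D=N^\beta$, so that $N/D=|S|/d$. From $d^{1+\eta/4}<|S|\le d^{1/\beta}$, we get
\begin{equation}\label{eq:params}
N^\eps\ge d^{\eta\eps/4}=M^{70/\beta}\qquad\text{and}\qquad R^2\le M^{70}\le D\le d.
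\end{equation}
Use Lemma~\ref{lem:color} to color $S$ with $s=R\lceil d/D\rceil$ colors, so that each color class has at most $3N/R$ nodes and each node of $S$ has at most $3D/R$ neighbors in each class. Group the colors into $\lceil d/D\rceil$ \emph{blocks} of $R$ consecutive colors. Let $L=36T\max\{D,\,D^3/N\}$.

\item For each $a\in S$ and each two blocks $I,J$, possibly equal, repeat the following test until it passes.

Let $Y_a$ be the set of neighbors of $a$ in $S$ with a color in $I\cup J$. For $b\in Y_a$, let $X_b$ be the set of neighbors of $b$ in $S$ with the same color as $a$. The test \emph{passes} if $e(X_b,Y_a)<L$ for all $b\in Y_a$.

If it fails for some $b$, perform a \emph{removal}. Apply Lemmas~\ref{lem:walk} and~\ref{lem:remove} to $P_0=(X_b,Y_a)$ in the whole current graph $G$, obtaining a pair $P=(X,Y)$, a list of triangles and a set $S'$. Call $\Solve(S')$ if $S'\ne\emptyset$. Then delete from $G$ all remaining edges between $X$ and $Y$.

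\item Pad each of the $s^3$ slices of $G[S]$ with isolated nodes to $N'=\lceil(72T)^{1/\beta}N\rceil$ nodes, and run $\mathcal A$ on it.
\end{enumerate}

Both $X_b$ and $Y_a$ have at most $6D$ nodes. So when a test fails, $g(P_0)\ge L/(6D)\ge M^9$, as Lemma~\ref{lem:walk} requires. Also, $p(P_0)\ge L/(36D^2)\ge TD/N=Td/|S|$. Lemma~\ref{lem:remove} then gives $|S'|\le3M^9|S|/T\le|S|/M$, so the recursion has depth $O(1)$. At least one edge disappears during each removal, so the algorithm terminates.

Every instance solved in step 1 or step 4 has $n^{\Omega(1)}$ nodes. Hence, in the case of Exact Triangle, its weights are still polynomially bounded.

\paragraph{The slices have Property~\ref{prop}.}
Let $H$ be a slice in step 4. It has at most $9N/R\le N$ nodes and maximum degree at most $6D/R\le D$. A test that has passed would still pass after further deletions, so all tests of this call hold in the current graph.

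Consider an edge $ab$ of $H$ and a $4$-cycle $a,b,x,y$ in $H$. Two of its nodes are in the same part. They are therefore opposite on the cycle and have the same color. Suppose that they are $a$ and $x$. Let $I$ and $J$ be the blocks containing the colors that $H$ uses in the two parts not containing $a$. In the test for $a,I,J$, we have $b,y\in Y_a$ and $x\in X_b$, so there are fewer than $L$ such cycles. The same holds when $b$ and $y$ are in the same part. Thus $ab$ lies on fewer than
\[
2L=72T\max\{N^\beta,N^{3\beta-1}\}
\]
four-cycles of $H$. Let $\gamma=\max\{\beta,3\beta-1\}$. Since $\gamma\ge\beta$, we have $(N')^\gamma\ge72TN^\gamma=2L$. So the padded slice has Property~\ref{prop}.

\paragraph{Correctness.}
When $\Solve(S)$ returns, every triangle of the current graph $G[S]$ is covered, by step 1 or step 4.

Now consider a triangle that is destroyed by the deletion at the end of a removal. It has an edge between $X$ and $Y$, and it was present throughout the removal. By Lemma~\ref{lem:remove}, it was listed or lies inside $S'$. In the second case, it was covered by the time $\Solve(S')$ returned. So all destroyed triangles are covered, and the top-level call covers the rest.

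\paragraph{Running time.}
The \emph{weight} of a removal is the value of $e(P)$ when $P$ is found. If two removals are performed by calls at the same recursion depth, then one ends before the other begins. Their weights therefore count disjoint sets of edges, each edge at most twice. As the depth is constant, the total weight of all removals is $O(nd)$. By Lemma~\ref{lem:remove}, it follows that
\begin{equation}\label{eq:total}
\sum_{\text{calls }\Solve(S)}|S|=O(M^9n).
\end{equation}

At the start of each call, we build the adjacency lists of $G[S]$ in $\OO(d|S|)$ time, and after step 2 we sort them by color. Edges that are deleted later are simply skipped when a list is scanned. One test then takes $\OO(D^2/R)$ time. Indeed, scanning $X_y$ for all $y\in Y_a$ gives $\deg_{Y_a}(x)$ for all nodes $x$ with the color of $a$, and a second scan gives every $e(X_b,Y_a)=\sum_{x\in X_b}\deg_{Y_a}(x)$.

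Apart from its recursive call, a removal of weight $w$ takes $\OO(dw/M)$ time. This also pays for the failed test that caused it, since $w\ge L/M^4\ge D$. All removals and failed tests thus take $\OO(nd^2/M)$ time.

It remains to bound the other work done in one call. We use~\eqref{eq:params}.
\begin{itemize}
\item Step 1 takes $O(|S|\,d^{(1+\eta/4)(2-\eta)})\le O(|S|\,d^{2-\eta/2})\le O(|S|d^2/R)$ time.
\item Step 2 takes $\OO(s\,d|S|)=\OO(|S|d^2R/D)\le\OO(|S|d^2/R)$ time.
\item There are $O(|S|d^2/D^2)$ tests that pass, and they take $\OO(|S|d^2/R)$ time.
\item In step 4, each slice is built and solved in $\OO((N')^{1+2\beta-\eps})=\OO(T^{2+1/\beta}N^{1-\eps}D^2)$ time. There are $O(R^3d^3/D^3)$ slices, and $Nd/D=|S|$. The total is
\[
\OO\bigl(|S|d^2\cdot R^3T^{2+1/\beta}N^{-\eps}\bigr)\le\OO\bigl(|S|d^2\cdot M^{50+10/\beta-70/\beta}\bigr)\le\OO(|S|d^2/M^{10}).
\]
\end{itemize}
Summing these bounds over all calls with~\eqref{eq:total} gives $\OO(nd^2/M)$.
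\end{proof}

\section{Cycle Listing, Distance Oracles and \texorpdfstring{$4$}{4}-Cycle Detection}\label{sec:apps}

By Theorem~\ref{thm:main}, we may now start from a graph $G$ with Property~\ref{prop}, with parts $V_1,V_2,V_3$. Throughout this section, $\beta\le1/2$ and $d=n^\beta$. The reductions in this section are randomized.

Each edge of $G$ lies on at most $d$ four-cycles, so $G$ has at most $nd^2/8$ of them. Its adjacency matrix $A$ therefore satisfies $\tr A^4\le2nd^2+nd^2=3nd^2$. All eigenvalues of $A$ lie in $[-d,d]$, so $\tr A^k\le d^{k-4}\tr A^4$ for $k\ge4$. Also, $\tr A^3\le(\tr A^2\cdot\tr A^4)^{1/2}$. Consequently,
\begin{equation}\label{eq:cycles}
\text{$G$ has at most $nd^{3/2}$ triangles, and at most $nd^{k-2}$ $k$-cycles for every $k\ge4$.}
\end{equation}

We first recover the statement that Jin and Xu~\cite{JX23} proved under the $3$SUM hypothesis and used as the starting point for their graph lower bounds.

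\begin{theorem}\label{thm:jx}
Under the All-Edges hypothesis, All-Edges Sparse Triangle requires $n^{2-o(1)}$ time on $n$-node graphs with maximum degree at most $\sqrt n$ and at most $n^{k/2}$ $k$-cycles for every $k\ge3$.
\end{theorem}
\begin{proof}
By~\eqref{eq:cycles}, only the case $k=3$ needs attention. Suppose that such graphs can be solved in $O(n^{2-\eps})$ time, and let $t=\lceil n^{\eps/4}\rceil$. By symmetry, it suffices to answer for the edges between $V_1$ and $V_2$.

Sample each node of $V_3$ with probability $\Theta(\log n)/t$, and list the triangles through the sampled nodes in $\OO(n^2/t)$ time. Answer yes for their edges between $V_1$ and $V_2$, and delete those edges. This does not affect the other answers that we need. With high probability, at most $tn^{3/2}$ triangles remain. After padding to $tn$ nodes, the graph meets all the conditions, and we solve it in $O(n^{2-\eps/2})$ time.
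\end{proof}

The next two theorems use reductions from~\cite{JX23,ABF23}, which we include for completeness. We need the following standard gadget. For a tripartite graph $H$, let $H^+$ be obtained by adding a copy $V_1'$ of $V_1$, moving the edges between $V_3$ and $V_1$ to $V_1'$, and joining each node of $V_1$ to its copy. The $4$-cycles of $H^+$ that use one of the joining edges correspond exactly to the triangles of $H$. A node and its copy have no common neighbor, so the other $4$-cycles of $H^+$ correspond to distinct $4$-cycles of $H$.

\begin{theorem}\label{thm:list}
Under the All-Edges hypothesis for $\beta\le1/2$, there is no $\eps>0$ for which all $t$ four-cycles of an $m$-edge graph can be listed in $O(m^{1+\beta/(1+\beta)-\eps}+t\,m^{o(1)})$ time. For $\beta=1/2$, this rules out $O(m^{4/3-\eps}+t)$ time, and $O(n^{2-\eps}+t)$ time is ruled out as well.
\end{theorem}
\begin{proof}
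We may assume that $\eps\le\beta$. Color the nodes of $G$ independently at random with $s=\lceil n^{\eps/4}\rceil$ colors, and list the $4$-cycles of $H^+$ for every slice $H$. This finds all triangles of $G$.

A given $4$-cycle lies in a given slice with probability $s^{-4}$. So by~\eqref{eq:cycles}, the expected total output is $O(nd^{3/2}+nd^2/s)$. Each $H^+$ has $O(n)$ nodes and $O(nd)$ edges, so the remaining cost is $O(s^3n^{1+2\beta-\eps})$. Both terms are polynomially smaller than $nd^2$.
\end{proof}

\begin{theorem}\label{thm:oracle}
Under the All-Edges hypothesis, for every integer $k\ge2$ and every $\eps>0$, no distance oracle for $m$-edge unweighted graphs has stretch $k$, preprocessing time $O(m^{1+1/k-\eps})$ and query time $m^{o(1)}$.
\end{theorem}
\begin{proof}
We may assume that $\eps<1/k$. Let $\gamma=\eps/4$, $\Delta=n^{1/(2k-2)-\gamma}$ and $\Gamma=n^{\gamma/4}$. By symmetry, it suffices to answer for the edges between $V_1$ and $V_3$.

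Randomly color $V_1\cup V_3$ with $s=\lceil\sqrt n/\Delta\rceil$ colors and $V_2$ with $s'=\lceil\sqrt n/\Gamma\rceil$ colors. In each slice, build an oracle for the edges incident to $V_2$, and query the endpoints of every edge between $V_1$ and $V_3$. If the estimate is at most $2k$, check directly whether the edge is in a triangle of the slice. Every edge in a triangle of the slice gets checked. With high probability, each check takes $\OO(\Gamma)$ time, and each oracle is built on $O(\sqrt n\Delta\Gamma)\le O(n^{k/(2k-2)})$ edges.

The preprocessing takes $O((n^2/\Delta)\cdot n^{1/(2k-2)-\eps/2})=O(n^{2-\gamma})$ time in total. There are $O(s'n^{3/2})=O(n^2/\Gamma)$ queries.

A checked edge closes a $(2j+1)$-cycle of the slice, for some $j\le k$, with $j$ nodes in $V_2$ and no other edge between $V_1$ and $V_3$. For $j=1$, there are at most $n^{7/4}$ such cycles over all slices, by~\eqref{eq:cycles}. For $j\ge2$, their expected number is at most $n^{j+1/2}(ss')^{1-j}\le n^{3/2}(\Delta\Gamma)^{j-1}$. The checks thus take $\OO(n^{7/4}\Gamma+n^{3/2}\Delta^{k-1}\Gamma^k)\le\OO(n^{2-\gamma/2})$ expected time. Altogether, the running time is truly subquadratic.
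\end{proof}

For detection, we have to remove every $4$-cycle. As in~\cite{ABKZ22}, we do this inside random slices. Because Property~\ref{prop} bounds the number of $4$-cycles on each edge, we can afford to simply delete all edges that lie on one.

\begin{theorem}\label{thm:detect}
Under the Detection hypothesis for $\beta\le1/2$, each of the following requires $m^{1+\beta/2-o(1)}$ time: Triangle Detection in graphs without $4$-cycles, $4$-Cycle Detection, and approximating the girth within any constant factor below $5/3$. For $\beta=1/2$, they require $m^{5/4-o(1)}$ time and $n^{5/3-o(1)}$ time.
\end{theorem}
\begin{proof}
Let $H$ be a tripartite graph without $4$-cycles. It has a triangle if and only if $H^+$ has a $4$-cycle, and its girth is either $3$ or at least $5$. So it suffices to rule out an $O(m^{1+\beta/2-\eps})$-time algorithm for detecting a triangle in such graphs.

Color the nodes of $G$ independently at random with $s=\lceil\sqrt{6d}\,\rceil$ colors. List the $4$-cycles of every slice, and answer yes if the nodes of any of them span a triangle. Otherwise, delete from each slice all edges that lie on one of its $4$-cycles, and run the algorithm on what is left of the slice.

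\paragraph{Correctness.}
The algorithm is only run on subgraphs of $G$ without $4$-cycles. Fix a triangle $\tau$ of $G$ and the colors of its nodes, and let $H$ be the slice containing it. At most $3d$ four-cycles of $G$ use an edge of $\tau$ and two nodes outside $\tau$, and each of them lies in $H$ with probability $1/s^2$. So with probability at least $1/2$, none of them does. In that case, either a $4$-cycle of $H$ contains all three nodes of $\tau$, or no edge of $\tau$ is deleted from $H$. In both cases we answer yes. Repetition makes the error small.

\paragraph{Running time.}
With high probability, every node has $O(d/s)$ neighbors of each color, and each slice has $O(n/s)$ nodes and $O(nd/s^2)=O(n)$ edges.

A $4$-cycle in a slice has two opposite nodes with the same part and color. We enumerate the $O(nd^2/s)$ paths of length two whose endpoints share a part and a color, sort them by endpoints, and combine every two paths with the same endpoints. The expected number of cycles produced is $O(nd^2/s)$. So is the expected number of pairs consisting of a $4$-cycle and a slice containing it, which is at most $s^3\cdot s^{-4}\cdot nd^2/8$.

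There are $O(d^{3/2})$ slices, so the expected total time is
\[
\OO\bigl(nd^{3/2}+d^{3/2}n^{1+\beta/2-\eps}\bigr)=\OO\bigl(nd^{3/2}+nd^2/n^{\eps}\bigr).
\]
By Theorem~\ref{thm:main}, this contradicts the hypothesis. For $\beta=1/2$, the slices have $O(n^{3/4})$ nodes and the bound is $n^{5/4}=(n^{3/4})^{5/3}$ per slice, which gives the statement in terms of nodes.
\end{proof}

\subsection{Discussion}

Theorem~\ref{thm:detect} falls short of the $O(m^{4/3})$ upper bound for $4$-Cycle Detection~\cite{AYZ97}. It is tight for graphs of maximum degree $O(m^{1/4})$, which is what the reduction produces, since these can be solved in $\OO(m^{5/4})$ time by enumerating paths of length two. A higher bound from regular graphs would need no-instances of degree polynomially above $n^{1/3}$. At that density, a typical edge of a random graph lies on many $4$-cycles, so slicing and deleting no longer works. We leave this case open.

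Theorem~\ref{thm:main} is unconditional, and it keeps its content if the hypotheses fail. For example, it turns an $O(n^{2-\eps})$-time algorithm for All-Edges Sparse Triangle under Property~\ref{prop} with $\beta=1/2$ into an $O(n^{2-\eps/2000})$-time algorithm for all graphs of degree $\sqrt n$. We have not optimized the constant, and we do not know whether $\delta=\eps-o(1)$ is possible. We also do not know whether Hypothesis~\ref{hyp:ae} follows from the assumption that All-Edges Sparse Triangle requires $m^{4/3-o(1)}$ time on graphs with no degree bound.

\begin{thebibliography}{AASW26}

\bibitem[AASW26]{AASW26}
A.~Abboud, S.~Akmal, R.~Safier, and N.~Wallheimer.
Lower bounds for structured OMv, APSP, and triangle detection.
arXiv:2611.39095, 2026.

\bibitem[ABF23]{ABF23}
A.~Abboud, K.~Bringmann, and N.~Fischer.
Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics.
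In \emph{STOC}, 2023.

\bibitem[ABKZ22]{ABKZ22}
A.~Abboud, K.~Bringmann, S.~Khoury, and O.~Zamir.
Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond.
In \emph{STOC}, 2022.

\bibitem[ABS15]{ABS15}
S.~Arora, B.~Barak, and D.~Steurer.
Subexponential algorithms for unique games and related problems.
\emph{J. ACM}, 62(5), 2015.

\bibitem[AKLS23]{AKLS23}
A.~Abboud, S.~Khoury, O.~Leibowitz, and R.~Safier.
Listing 4-cycles.
In \emph{FSTTCS}, 2023.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem[AYZ97]{AYZ97}
N.~Alon, R.~Yuster, and U.~Zwick.
Finding and counting given length cycles.
\emph{Algorithmica}, 17(3), 1997.

\bibitem[CW90]{CW90}
D.~Coppersmith and S.~Winograd.
Matrix multiplication via arithmetic progressions.
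\emph{J. Symbolic Comput.}, 9(3), 1990.

\bibitem[CX24]{CX24}
T.~M. Chan and Y.~Xu.
Simpler reductions from Exact Triangle.
In \emph{SOSA}, 2024. arXiv:2310.11575.

\bibitem[JX23]{JX23}
C.~Jin and Y.~Xu.
Removing additive structure in 3SUM-based reductions.
In \emph{STOC}, 2023.

\bibitem[Rag88]{Rag88}
P.~Raghavan.
Probabilistic construction of deterministic algorithms: approximating packing integer programs.
\emph{J. Comput. Syst. Sci.}, 37(2), 1988.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
\emph{J. ACM}, 52(1), 2005.

\bibitem[VX20]{VX20}
V.~Vassilevska Williams and Y.~Xu.
Monochromatic triangles, triangle listing and APSP.
In \emph{FOCS}, 2020.

\end{thebibliography}

\end{document}
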